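\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Minimal unfolding of isolated fixed points]{Minimal unfolding of isolated fixed points of area-preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37C25, 37E30, 58K60; Secondary 14H20, 58K05}
\keywords{Fixed point index, generating functions, real Morsifications, flat singularities}

\begin{abstract}
Let $z_0$ be an isolated fixed point, of index $i$, of a smooth area-preserving surface diffeomorphism. We prove that an arbitrarily $C^\infty$-small area-preserving perturbation, supported near $z_0$, replaces $z_0$ by exactly $|i|$ nondegenerate fixed points. No finite type condition is assumed. In particular, fixed points of index zero can always be removed, and a question of Addas-Zanata and Salom\~ao has a positive answer for all smooth maps. The result comes from the analogous statement for critical points of smooth functions of two variables. For real-analytic singularities of corank at most two, it shows that the least number of real critical points of a Morsification is the absolute value of the index, which answers a question of Vassiliev in that corank.
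\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a surface with an area form, and let ${\rm Diff}^\infty(M)$ be the group of smooth diffeomorphisms preserving this form. If $z_0$ is an isolated interior fixed point of $f\in{\rm Diff}^\infty(M)$, a generic small perturbation splits $z_0$ into nondegenerate fixed points. Their number is at least the absolute value of the Lefschetz index of $z_0$. This paper is about the following question.

\vspace{0.3cm}

{\bf (Q)} Is this lower bound attained by area-preserving maps arbitrarily $C^\infty$-close to $f$?

\vspace{0.3cm}

Addas-Zanata and Salom\~ao \cite{AS} asked this for a disk map whose only fixed point is tangent to the identity. After blowing up the fixed point, they proved that a rigid translation creates no fixed points in the real-analytic case, and gave a smooth example in which it does. We show that the answer to (Q) is always positive. First we fix some terminology.

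\begin{defi}
\begin{enumerate}
\item The index of an isolated fixed point of $f$ is the degree of $f(z)-z$ around it. The point is nondegenerate if $1$ is not an eigenvalue of $Df$.
\item The index of an isolated critical point of a function $S$ is the degree of $\nabla S$ around it. An extremum is a local maximum or minimum.
\item The Milnor number $\mu\le\infty$ is the codimension of the Jacobian ideal in the ring of formal power series. The point is flat if all derivatives of $S$ of positive order vanish there.
\end{enumerate}
\end{defi}

\begin{theo}\label{maps}
Let $z_0$ be an interior fixed point of $f\in{\rm Diff}^\infty(M)$, let $V$ be a neighbourhood of $z_0$ containing no other fixed point, and let $i$ be the index of $z_0$. There is $g\in{\rm Diff}^\infty(M)$, arbitrarily $C^\infty$-close to $f$ and equal to $f$ outside a compact subset of $V$, with exactly $|i|$ fixed points in $V$, all nondegenerate.
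\end{theo}

\begin{remark}
If $z_0$ is degenerate, it is thus replaced by one elliptic point when $i=1$, by nothing when $i=0$, and by $|i|$ hyperbolic points when $i<0$. These are all the possibilities, since $i\le1$ by a theorem of Simon \cite{Si}. Removal of points of index zero in weaker topologies goes back to Simon and Titus \cite{ST}, for $C^1$ perturbations, and to Slaminka \cite{Sl}, for area-preserving homeomorphisms.
\end{remark}

The case $i=1$ answers question (Q1) of \cite{AS} for smooth maps of the closed unit disk $\D$.

\begin{theo}\label{disk}
Let $\hat h\in{\rm Diff}^\infty(\D)$ satisfy ${\rm Fix}(\hat h)=\{0\}$ and $D\hat h(0)=Id$. There is $\hat g\in{\rm Diff}^\infty(\D)$, arbitrarily $C^\infty$-close to $\hat h$, such that ${\rm Fix}(\hat g)=\{0\}$ and $D\hat g(0)$ is an irrational rotation.
\end{theo}

Generating functions reduce these statements to our main result.

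\begin{theo}\label{main}
Let $S$ be a smooth function on an open set $V\subset\R^2$ with a single critical point, of index $i$. For all $k\in\mathbb N$ and $\epsilon>0$ there is a smooth function $\tilde S$ such that $\tilde S-S$ has compact support in $V$, $\|\tilde S-S\|_{C^k}<\epsilon$, and $\tilde S$ has exactly $|i|$ critical points, all nondegenerate.
\end{theo}

The proof also gives the following statement in the analytic category.

\begin{theo}\label{morsif}
Let $f:(\R^n,0)\to(\R,0)$ be a real-analytic germ with a critical point of finite Milnor number and index $i$, whose Hessian has corank at most $2$. There is an analytic deformation $f_t$ of $f$ which, for small $t>0$, has exactly $|i|$ real critical points near the origin, all nondegenerate.
\end{theo}

Herman asked whether a topologically trivial critical point of finite Milnor number can be removed by a deformation; see Teissier \cite{Te}. Gusein-Zade \cite{GZ} proved this in two variables, which is the case $i=0$ of Theorem \ref{morsif}; see also \cite{GL}. Vassiliev \cite[Problem 6B]{Va} asked for the least number of real critical points of a Morsification. He gave two lower bounds, the index and a homological one, and asked whether they agree in corank two and whether the second is sharp. Theorem \ref{morsif} answers both questions in corank two. Proskurnin \cite{Pr} obtained minimal Morsifications for quasihomogeneous germs and for germs with smooth branches. We know of no earlier proof of Theorem \ref{morsif} for general $i$, or of Theorem \ref{main} for general smooth germs, even when $i=0$.

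\begin{remark}
Our estimates lose derivatives. We make no claim about $C^k$-small perturbations of maps that are only of class $C^k$.
\end{remark}

The proof of Theorem \ref{main} perturbs $S$ repeatedly without ever creating an extremum. Additivity of the index then forces the final count. If $\mu<\infty$, we lower $\mu$ by a perturbation chosen at the last free point of the resolution of $\{S=0\}$. Deforming a curve on its resolution is an idea of A'Campo \cite{AC} and Gusein-Zade, and the induction on $\mu$ follows \cite{GZ}. The main point here is an inequality which locates all possible extrema.

If the Taylor series is nonzero but $\mu=\infty$, the difficulty lies along its multiple real branches. There $S$ is a path of polynomials in one variable, whose critical points may be born and die infinitely often. Working with critical values as in Cerf theory \cite{Ce}, we replace the end of this path by a bounded number of cancellations. The algebraic lemma of Yomdin and Gromov makes the new path $C^k$-small.

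If $S$ is flat, we rebuild it on a small disk, straightening its level curves into chords. The derivatives are controlled by an estimate on the gaps between critical values, of the kind introduced by Yomdin \cite{Yo1}.

\section{Models and paths of functions}

From now on $S$ is smooth near $0\in\R^2$, $S(0)=0$, and $0$ is an isolated critical point of index $i$.

\subsection{Allowed perturbations}

We start with a standard fact, in which no smallness is required.

\begin{lemma}\label{model}
One can modify $S$ in any neighbourhood of $0$ so that it has at most one critical point there. In suitable smooth coordinates, the germ at this point is $\pm(x^4+y^4)$ if $0$ is an extremum of $S$, and ${\rm Re}\,(x+\sqrt{-1}\,y)^r$ with $r=1-i\ge1$ otherwise. In particular, $i=1$ for an extremum and $i\le0$ in all other cases.
\end{lemma}

\begin{proof}
Take a small closed disk $D$ around $0$ with boundary transverse to $\{S=0\}$. Take $\epsilon>0$ so small that $S|_{\partial D}$ has no critical value in $[-\epsilon,\epsilon]$. Let $N$ be the component of $D\cap\{|S|\le\epsilon\}$ containing $0$. A closed level curve in $D$ surrounds an extremum, which can only be $0$. Hence $N$ has no holes.

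If $0$ is an extremum, $N$ is a disk bounded by a level curve. Otherwise $\partial N$ consists of $2r$ arcs of $\partial D$, on which $S$ alternately increases and decreases between $-\epsilon$ and $\epsilon$, joined by level arcs. The model function has a region of the same kind. A diffeomorphism between the two regions can be chosen to identify the functions near the boundary. We use it to transplant the model. The index is unchanged, so $i=1$ in the first case and $i=1-r$ in the second.
\end{proof}

\begin{defi}
We call $S$ \emph{good} if Theorem \ref{main} holds for it on every small neighbourhood of $0$. A smooth function close to $S$ on a fixed neighbourhood of $0$ is an \emph{allowed} perturbation if it has finitely many critical points there and
\begin{itemize}
\item it has only one critical point, when $0$ is an extremum of $S$;
\item it has no extremum, when $0$ is not an extremum of $S$.
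\end{itemize}
\end{defi}

We shall use the following principle throughout. \emph{If, for every $k$, $S$ is a $C^k$-limit of allowed perturbations whose critical points are all good, then $S$ is good.} Indeed, such a perturbation can be cut off in a fixed annulus where $dS\ne0$. By Lemma \ref{model}, the absolute values of the indices of its critical points add up to $|i|$. Each of these points can then be treated separately.

\subsection{Paths}

We consider smooth paths $\gamma$, defined on $[0,1]$, either of functions on the circle or of monic real polynomials of a fixed degree. A path is also a function of two variables, and it is \emph{regular} if this function has no critical point. Equivalently, $\dot\gamma(t)$ is nonzero at every critical point of $\gamma(t)$. Two paths $\gamma_1,\gamma_2$ \emph{match} if $\gamma_1(1)=\gamma_2(0)$ and, at each critical point of this function, $\dot\gamma_1(1)$ and $\dot\gamma_2(0)$ are nonzero and of the same sign.

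\begin{lemma}\label{splice}
Let $\gamma_1,\dots,\gamma_N$ be paths, each matching the next. Let $\kappa_j:[j-1,j]\to[0,1]$ be smooth nondecreasing surjections, constant near the times $1,\dots,N-1$, with $\kappa_1'(0)>0$ and $\kappa_N'(N)>0$. The concatenation of the paths $\gamma_j\circ\kappa_j$ is a $C^\infty$-limit of paths which agree with it near $0$ and $N$, and whose critical points are, up to reparametrization, exactly those of the $\gamma_j$.
\end{lemma}

\begin{proof}
Extend $\kappa_j$ to $[0,N]$ by constants. Approximate it by a map $\tilde\kappa_j$ onto $[0,1]$ whose derivative is positive on $(j-1-\delta,j+\delta)\cap[0,N]$ and zero elsewhere, with no change near $0$ and $N$. Consider
$$\gamma_1(0)+\sum_j\big(\gamma_j\circ\tilde\kappa_j-\gamma_j(0)\big).$$
At distance at least $\delta$ from the junction times, this is a regular reparametrization of a single $\gamma_j$. Within $\delta$ of the time $j$, it is close to $\gamma_j(1)$, and its velocity is a positive combination of vectors close to $\dot\gamma_j(1)$ and $\dot\gamma_{j+1}(0)$. By the matching condition, there is no critical point there.
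\end{proof}

The complexity of a semialgebraic path is measured by the number and the degrees of the polynomials defining its graph.

\begin{lemma}\label{YG}
Let $\gamma:[0,1]\to[-1,1]^d$ be smooth and semialgebraic. There is a smooth nondecreasing surjection $\kappa:[0,1]\to[0,1]$, constant near the ends, such that $\|\gamma\circ\kappa\|_{C^k}$ is bounded in terms of $k$, $d$ and the complexity of $\gamma$.
\end{lemma}

\begin{proof}
The algebraic lemma \cite{Yo2,Gr,BN} divides $[0,1]$ into a bounded number of intervals, each with an increasing parametrization $\kappa_j$ by $(0,1)$ such that $\kappa_j$ and $\gamma\circ\kappa_j$ have $C^{k+1}$ norm at most $1$. Compose each $\kappa_j$ with a fixed smooth step function, concatenate, and approximate the result in $C^k$ by a smooth nondecreasing map.
\end{proof}

\section{Proof of Theorem \ref{main}: finite Milnor number}\label{finite}

\begin{prop}\label{propfinite}
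If $\mu(S)<\infty$, then $S$ is good.
\end{prop}

By finite determinacy we may assume that $S$ is real-analytic. We argue by induction on $\mu$, the case of a nondegenerate point being trivial. It suffices to find allowed analytic perturbations whose critical points have smaller Milnor numbers. We use two classical facts; see \cite{AGV,LR,Wa}.
\begin{itemize}
\item[(F1)] The Milnor numbers of the complex critical points of a small perturbation add up to $\mu$.
\item[(F2)] An analytic family of plane curve germs with constant Milnor number is equisingular. In particular the multiplicity, the number of branches and their multiplicity sequences are constant.
\end{itemize}

\subsection{Definite factors}\label{definite}

Write $S=FK$, where $F$ is the product of the real branches and $K$, the product of the others, is positive off the origin. If there is no real branch, $0$ is an extremum, and we let $G$ be any definite quadratic form with the sign of $S$. If there are both real and nonreal branches, we let $G=F$. In both cases $SG\ge0$.

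We claim that in a fixed punctured neighbourhood of $0$, no function $S+\epsilon G$ with $\epsilon>0$ has a critical point. Otherwise the curve selection lemma \cite{Mi} gives an analytic arc from $0$ along which $dS$ is a negative multiple of $dG$. Since $SG\ge0$, both functions vanish on this arc. Then $G=F$ and $dS=K\,dF$ on the arc, a contradiction.

So $S+\epsilon G$ is allowed. In the first case it is nondegenerate. In the second it equals $F(K+\epsilon)$, and $\mu$ drops by (F2).

\subsection{A chart on the resolution}

We may now assume that all branches of $S$ are real. Then so are all centres of the minimal embedded resolution of $\{S=0\}$. A centre is \emph{free} if it is the origin or lies on only one exceptional component.

Fix a free centre $p$ and blow up the centres preceding it. Let $\E$ be the preimage of the origin. We regard functions on the plane as functions on the new surface. Write $S=HF$, where $F$ is the product of the branches passing through $p$. If $p\ne0$, let $E$ be the exceptional component through $p$, and let $d$ be its intersection number with the strict transform of $F$. If $p=0$, let $d$ be the multiplicity of $S$.

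\begin{lemma}\label{chart}
There are coordinates $(u,v)$ at $p$, a unit $e$ at $p$, an integer $a\ge0$, and analytic germs $G_{\alpha j}$ at $0\in\R^2$, for $\alpha+j\le d$, with the following properties. Near $p$,
$$S=e\,u^as,\qquad G_{\alpha j}=e\,u^{a+\alpha}v^j,$$
where $s(0,v)$ has order $d$ and no branch of $s$ is tangent to $\{v=0\}$. The quotients $G_{\alpha j}/S$ are analytic at every point of $\E\setminus\{p\}$. If $p\neq0$, then $a>0$ and $E=\{u=0\}$.
\end{lemma}

\begin{proof}
If $p=0$, take generic linear coordinates, $a=0$ and $e=1$. Otherwise choose three real smooth germs transverse to $E$ at points lying on no other component. The first passes through a point other than $p$. The other two pass through $p$, with distinct generic tangents. Let $\ell,\ell_1,\ell_2$ be equations of their images in the plane.

The orders of a function along the exceptional components are determined by the intersection numbers of its strict transform with them, because the intersection matrix is nondegenerate. So $\ell,\ell_1,\ell_2$ have the same orders, and those of $F$ are $d$ times as large. On $E$, the functions $\ell_1/\ell$ and $\ell_2/\ell$ have the same zero and the same pole. After scaling $\ell_2$, they agree on $E$. Now take
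$$u=(\ell_2-\ell_1)/\ell,\qquad v=\ell_1/\ell,\qquad G_{\alpha j}=H\ell^du^\alpha v^j,$$
and define $e$ and $a$ by $H\ell^d=e\,u^a$.
\end{proof}

Choose for $p$ a free centre which is followed by no other free centre. All later blow-ups over $p$ are then toric in the coordinates $(u,v)$. Hence every branch of $s$ has the form $v^{n'}-c_ku^{q'}+\cdots$, where $n'\ge q'\ge1$ are coprime, $c_k$ is real and nonzero, and the dots denote terms of higher weight. Branches of the same type $(n',q')$ have distinct $c_k$. Each type gives an edge of the Newton polygon of $S$. The terms of $S$ on this edge add up to a constant multiple of
\begin{equation}\label{edge}
u^Iv^\delta\prod_k(1-W/c_k),\qquad W=v^{n'}/u^{q'},
\end{equation}
where $(I,\delta)$ is the end of the edge nearer to the $u$-axis.

Let $m$ be the multiplicity of $s$. The vertex on the $u$-axis is a monomial $c\,u^{a+m}$. We call it the first vertex, and the edge through it the first edge. Let $(n,q)$ be the type of this edge, and put $\Sigma=-\sum1/c_k$, the sum being over this edge. Since $p$ is a centre, $d\ge2$, so we cannot have $n=m=1$. We distinguish four cases.
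\begin{itemize}
\item[(A)] $n\ge3$. We put $G=\pm G_{m-q,\,n-2}$.
\item[(B)] $n\le2$ and $m\ge2$. We put $G=\pm G_{1,0}$.
\item[(C)] $n=2$, $m=1$, and $H$ is not a unit. We put $G=\pm G_{0,0}$.
\item[(D)] $n=2$, $m=1$, and $H$ is a unit.
\end{itemize}
When $n=2$ we have $q=1$, and we may assume that $\Sigma\ne0$. This is automatic if the first edge carries one branch. Otherwise we first add a small multiple of $G_{m-1,2}$ to $S$. This changes $\Sigma$ and keeps the $c_k$ real and distinct. It is an equisingular deformation, so by (F1) it creates no critical point.

\subsection{Monomial perturbations}

\begin{lemma}\label{monomial}
In cases (A), (B) and (C), the sign of $G$ can be chosen so that, for small $\epsilon>0$, the function $S+\epsilon G$ is allowed and its critical points have Milnor numbers less than $\mu$.
\end{lemma}

\begin{proof}
Multiplying $u$ by a positive unit, we may assume that $G=\pm u^Av^j$ near $p$, with $A>0$. The field $Y=Av\partial_v-ju\partial_u$ is tangent to the level curves of $G$.

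\emph{Step 1: away from $p$.} Near a point of $\E\setminus\{p\}$ we have $S+\epsilon G=S\,(1+\epsilon G/S)$, and $|S|\le C|dS|$ by the \L ojasiewicz inequality. At a critical point, $|dS|\le C'\epsilon|S|$. For small $\epsilon$ this forces $dS=0$, so the point lies on $\E$. Therefore the critical points of $S+\epsilon G$ other than the origin tend to $p$ as $\epsilon\to0$.

\emph{Step 2: extrema lie in valleys.} These critical points lie on the analytic curve $YS=0$. Suppose that extrema occur for a sequence $\epsilon\to0$. We may assume that they lie on one half-branch of this curve, parametrized by $t>0$, along which $dS=-\epsilon(t)\,dG$. Neither $S$ nor $G$ vanishes identically on it. Since $\epsilon(t)\to0^+$, we have $SG<0$ on the half-branch, and $\epsilon'(t)>0$.

Write $S(t)$ and $G(t)$ for the restrictions. At the critical point,
$$S''(t)+\epsilon\,G''(t)=-\epsilon'(t)\,G'(t),$$
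and this has the sign of $S$. So the extremum must be a local minimum of $\sgn(S)(S+\epsilon G)$. In particular $|S|$ has a local minimum there along the level curve of $G$. Call such a point a \emph{valley point}. It is enough to choose the sign of $G$ so that $SG>0$ at all valley points near $p$ on such half-branches.

\emph{Step 3: locating the valleys.} At a valley point, $YS=0$ and $S\cdot Y^2S\ge0$. Suppose first that a single vertex monomial $u^Iv^\delta$ dominates $S$ along the half-branch. Then $YS=(A\delta-jI+o(1))S$. For every vertex except the first,
\begin{equation}\label{vertex}
A\delta-jI>0.
\end{equation}
This is clear if $j=0$. In case (A) it follows from $\delta\ge n>j$ and $I\le a+m-q=A$. So only the first vertex can occur, and only if $j=0$.

In that situation $W=v^n/u^q$ tends to $0$. If $n=1$, the conditions $S_v=0$ and $SS_{vv}\ge0$ give $\Sigma=0$ and $\Sigma^2-\sum c_k^{-2}\ge0$, which is impossible. If $n=2$, then $S_{vv}\sim2c\Sigma u^{a+m-1}$, so $\Sigma u>0$. The valley points then lie on one side of $E$, where $S\sim c\,u^{a+m}$ has a fixed sign. We give $G=\pm u^A$ that sign on that side.

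Suppose now that the half-branch corresponds to an edge \eqref{edge}, so that $W$ tends to a nonzero real number, again denoted $W$. It is not one of the $c_k$, because these are simple roots and $YS=0$. Put
$$x_k=\frac{W}{W-c_k},\qquad\theta=\frac{jI-A\delta}{An'+jq'}.$$
We have $YW=(An'+jq')W$ and $W\,dx_k/dW=x_k-x_k^2$. The valley conditions therefore give
\begin{equation}\label{key}
\sum_kx_k=\theta,\qquad\sum_kx_k^2\le\sum_kx_k.
\end{equation}
Hence $\theta>0$. By \eqref{vertex}, we are on the first edge and in case (A). There
$$\theta=\frac{j(A+q)}{An+jq}<1,$$
so \eqref{key} implies $|x_k|<1$ for all $k$. It follows that
$$1-\frac W{c_k}=\frac1{1-x_k}>0,\qquad\Sigma W=\sum_k\frac{x_k}{1-x_k}\ge\sum_kx_k>0.$$
Thus $S$ has the sign of $c\Sigma Wu^{a+m}=c\Sigma u^Av^n$. We take $G=\sgn(c\Sigma)\,u^Av^{n-2}$. If $\Sigma=0$ there are no valleys, and either sign will do.

\emph{Step 4: the origin is not an extremum.} In case (A), $u^{a+m}$ and $u^Av^{n-2}$ are vertices of the Newton polygon of $S+\epsilon G$. Their ratio changes sign, since $n$ and $q$ are not both even. In case (B), $S+\epsilon G$ changes sign across a smooth branch through $p$. In case (C), it changes sign across a branch of $H$. So $S+\epsilon G$ is allowed.

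\emph{Step 5: $\mu$ drops.} We find a complex branch through $p$, not contained in $\E$, along which $dS\wedge dG=0$ and $\ord G<\ord S$. In case (A), the equation $\sum x_k=\theta$ on the first edge has a complex solution $W\ne0$, because $0<\theta<1$. It gives a branch of $YS=0$ with the required property. In cases (B) and (C), take any branch of $\partial_v(S/u^a)=0$. Along it, $S/u^a$ has positive order, and in case (B) this order exceeds $\ord u$ because $m\ge2$.

On such a branch $dS=-\epsilon(t)\,dG$, where $\epsilon(t)$ is holomorphic, nonconstant and zero at $t=0$. So $S+\epsilon G$ has a complex critical point other than $0$. If $p\ne0$, the origin is still critical. If $p=0$, then $m\ge3$ and there are $m-1$ such branches. In either case there are at least two critical points, and (F1) concludes the proof.
\end{proof}

\subsection{The remaining case}

In case (D) the curve has one branch, and we take $H=1$. Its strict transform at $p$ is smooth and simply tangent to $E$. Let $p_1$ be the last free centre before $p$. If $p_1=0$, then $S=\pm(v^2-u^3)$ in suitable coordinates, and $\pm(v^2-u^3-\epsilon u)$ has no critical point.

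Assume that $p_1\ne0$, and let $\E,E,u,v,e,\ell$ now refer to Lemma \ref{chart} at $p_1$. The component through $p$ is toric. It corresponds to coprime weights $n\ge q\ge1$ for $u$ and $v$, where we reuse the letters $n,q$. Thus $d=2n$. After multiplying $S$, $u$ and $v$ by nonzero constants, we have
$$S=e\,u^{2b}(\varphi^2-\zeta),\qquad\varphi=v^n-u^q,\qquad e\,u^{2b}=\ell^{2n}.$$
Here $e>0$, $b$ is a positive multiple of $n$, and $\zeta$ has weighted order $2nq+1$. Smoothness of the branch at $p$ means that
\begin{equation}\label{zeta}
\zeta(t^n,t^q)=c\,t^{2nq+1}+\cdots,\qquad c\ne0.
\end{equation}
Using the symmetry $(u,v)\mapsto((-1)^nu,(-1)^qv)$, we assume that $c>0$. Let $Z=nu\partial_u+qv\partial_v$.

We construct a family $S_\tau$, analytic in $\sqrt\tau$, which for small $\tau>0$ has no critical point except the origin and is not equisingular to $S$. It is then allowed, since the index is unchanged, and $\mu$ drops by (F2).

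\medskip
\emph{The case of odd $n$.} Put $\eta=\tau^{(2q-1)n}$. Put $\epsilon=\tau^{(n-1)q}$ if $n\ge3$, and $\epsilon=0$ if $n=1$. Define
$$S_\tau=e\,u^{2b}s_\tau,\qquad s_\tau=\psi^2-\eta u-\zeta,\qquad\psi=\varphi+\epsilon v.$$
The difference $S_\tau-S$ is a small linear combination of the $G_{\alpha j}$. The multiplicities before $p_1$ are unchanged, and the multiplicity at $p_1$ drops from $2q$ to $1$. So $S_\tau$ is not equisingular to $S$.

By Step 1 above, it remains to exclude critical points with $u\ne0$ which tend to $p_1$ as $\tau\to0$. Along such a sequence put $R=\max(|u|^{1/n},|v|^{1/q},\tau)$. Divide every quantity by $R$ raised to its weight, with $\tau$ of weight $1$, and mark the result with a bar. Then $\bar s=\bar\psi^2-\bar\eta\bar u-R\bar\zeta$, where $\bar\zeta$ is bounded in $C^2$ and vanishes to second order at the origin. The critical point equations give
\begin{equation}\label{crit}
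\partial_{\bar v}\bar s=O(R)\,\bar s,\qquad\bar u\,\partial_{\bar u}\bar s=-(2b+o(1))\,\bar s.
\end{equation}
Pass to a subsequence along which $(\bar u,\bar v,\bar\tau)$ converges.

If $\lim\bar\tau>0$, then $\partial_{\bar v}\bar\psi>0$ in the limit. Equations \eqref{crit} give successively $\bar\psi=0$, $\bar u=0$ and $\bar v=0$ in the limit, so $\bar\tau=1$ eventually. The first equation now gives $\bar v=O(\bar u)$. Hence both $\bar s$ and $\bar u\,\partial_{\bar u}\bar s$ equal $-\bar u+O(\bar u^2)$. This contradicts the second equation.

If $\lim\bar\tau=0$, the limit is a nonzero point where $\varphi\varphi_v=0$ and $\varphi(u\varphi_u+b\varphi)=0$. This forces $\varphi=0$, so the limit is $(\sigma^n,\sigma^q)$ with $\sigma=\pm1$. The first equation gives $\bar\psi=O(R)$. As $Z\bar\psi\to0$, we obtain
$$\bar s=-\bar\eta\bar u-R\bar\zeta+o(R),\qquad Z\bar s=-n\bar\eta\bar u-(2nq+1)R\bar\zeta+o(R).$$
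By \eqref{crit}, $Z\bar s=-(2nb+o(1))\bar s$. So a combination of $\bar\eta\bar u$ and $R\bar\zeta$, with coefficients tending to positive limits, is $o(R)$. This is impossible, since $\bar u\to\sigma$ and $\bar\zeta\to c\sigma$ by \eqref{zeta}.

\medskip
\emph{The case of even $n$.} Now $q$ is odd, $b$ is even and $b\ge n>q$. The function $\phi=\ell^n\varphi(u,v)$ is analytic at $0\in\R^2$, and it equals $\sqrt e\,u^b\varphi$ near $p_1$. Put
$$S_\tau=S+2\epsilon\phi-\eta\,G_{0,1},\qquad\epsilon=\tau^{nb+nq},\qquad\eta=\tau^{2nq-q+1/2}.$$
The multiplicity of $S_\tau$ is that of $\phi$, which is half that of $S$.

The function $u/v$ is holomorphic near the complexification of $\E\setminus\{p_1\}$. It vanishes on $E$ and is constant on the other components, which are compact. So it vanishes on all of them, and $\phi/(\ell v)^n=1$ on $\E\setminus\{p_1\}$. Also $S/(\ell v)^{2n}$ is a unit on this connected set, and it is positive near $p_1$. Hence, near a point of $\E\setminus\{p_1\}$, both $S-\eta G_{0,1}$ and $\phi$ are positive units times even monomials in local equations of $\E$. If $u_1$ is one of these equations, then $u_1\partial_{u_1}S_\tau>0$ off $\E$. So again we only need to exclude critical points with $u\ne0$ tending to $p_1$.

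Near $p_1$ we have
$$S_\tau+\epsilon^2=(\phi+\epsilon)^2-N,\qquad N=e\,u^{2b}(\zeta+\eta v),$$
so the critical points satisfy $2(\phi+\epsilon)\,d\phi=dN$. Put $R=\max(|u|^{1/n},|v|^{1/q})$. Measured in the frame $u\partial_u,\ R^q\partial_v$, the differential of $\phi$ is at least a constant times $u^bR^{nq}$, and that of $N$ is $O(u^{2b}(R^{2nq+1}+\eta R^q))$. Therefore
\begin{equation}\label{band}
|\phi+\epsilon|\le C\,u^b\big(R^{nq+1}+\eta R^{q-nq}\big).
\end{equation}
If $R/\tau\to0$, then $\phi$ and the right-hand side are both $o(\epsilon)$, because $nb+q-nq\ge0$. This is absurd. So $R/\tau$ is bounded below, and \eqref{band} gives
\begin{equation}\label{band2}
\sqrt e\,\varphi+\epsilon u^{-b}=o(R^{nq}).
\end{equation}
Thus, along a subsequence, $(u/R^n,v/R^q)$ tends to a point $(1,\bar v)$ where $\varphi\le0$.

Write $\{f,g\}=f_ug_v-f_vg_u$, and let $\zeta_0$ be the leading part of $\zeta$. The equation $\{\phi,N\}=0$ becomes
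$$\eta\,(J_1+o(1))+R^{2nq+1-q}(J_2+o(1))=0,$$
where $J_1$ and $J_2$ are the values at $(1,\bar v)$ of $\{u^b\varphi,u^{2b}v\}$ and $\{u^b\varphi,u^{2b}\zeta_0\}$. A computation gives
$$J_1=-b(2n-1)\bar v^n-(b+q)<0.$$
If $\varphi(1,\bar v)<0$, then $R/\tau$ is bounded by \eqref{band2}. So $R^{2nq+1-q}=o(\eta)$, a contradiction. If $\varphi(1,\bar v)=0$, then $\bar v=\pm1$ and the Hamiltonian field of $u^b\varphi$ is a multiple of $Z$ at this point. By \eqref{zeta}, $u^{2b}v$ and $u^{2b}\zeta_0$ both have the sign of $\bar v$ there. Hence $J_2<0$ as well, again a contradiction. This proves Proposition \ref{propfinite}.

\section{Proof of Theorem \ref{main}: nonzero Taylor series}

\begin{prop}\label{proporder}
Suppose that $S$ is not flat. For every $k$, it is a $C^k$-limit of allowed perturbations whose critical points have finite Milnor numbers. These perturbations can be chosen with the same $2$-jet at $0$ as $S$.
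\end{prop}

\subsection{Flat paths of polynomials}

Let $d\ge2$, and let
$$f(u,y)=P_u(y)=y^d+\sum_{j<d}B_j(u)y^j,\qquad0\le u\le u_0,$$
where the $B_j$ are smooth and vanish to infinite order at $0$. Assume that $f$ has no critical point with $u>0$. Say that $f$ is \emph{positive} if $P_u>0$ on $\R$ for all small $u>0$.

Consider polynomials whose real critical points are nondegenerate. Such a polynomial is of \emph{type I} if its local maxima are positive and its local minima negative. It is of \emph{type II} if it has just one real critical point, a positive minimum.

\begin{lemma}\label{horn}
For every $k$ and all small $\rho>0$, there is a smooth family $\tilde P_u$ of monic polynomials of degree $d$ with the following properties.
\begin{itemize}
\item[(i)] $\tilde P_u=P_u$ for $u\ge2\rho$, and $\tilde P_u(y)$ has no critical point $(u,y)$ with $u>0$.
\item[(ii)] For $0<u\le\rho/2$ we have $\tilde P_u(y)=\tau^dP^\flat(y/\tau)$ with $\tau=e^{-\rho/u}$. The polynomial $P^\flat$ is of type II if $f$ is positive, and of type I otherwise.
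\item[(iii)] The derivatives of order at most $k$ of the coefficients of $\tilde P_u-P_u$ are bounded by $\rho u^k$.
\end{itemize}
\end{lemma}

\begin{proof}
After an arbitrarily small change near $u=\rho$, the real critical points of $P_\rho$ are nondegenerate and have distinct nonzero values. Label each of them with the sign $\sigma$ of $-\partial_uf$. All paths below run in the direction of decreasing $u$.

\emph{Step 1: the order of the cancellations.} Let $\Gamma$ be the line $u=\rho$, and let $\Pi$ be the region between $\Gamma$ and the line $u=0$. Call a critical point of $f|_\Gamma$ \emph{outer} if it is a local extremum of $f|_\Pi$, and \emph{inner} otherwise. So the outer points are the maxima with $\sigma=-1$ and the minima with $\sigma=1$.

There is no closed level curve in $\Pi$, since it would surround a critical point. Hence two level arcs issue from each inner point, and each ends transversally on $\Gamma$ or on $\{u=0\}$. Call such an arc \emph{returning} if it ends on $\Gamma$. Its \emph{base} is the segment of $\Gamma$ between its ends.

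An outer point $z$ is surrounded by nested half-disks. Each is bounded by a level arc and by a segment of $\Gamma$ on which $z$ is the only critical point. We let them grow by varying the level. They cannot grow forever, as the component of the relevant sublevel or superlevel set eventually contains the origin. Level curves cross $\{u=0\}$ transversally away from the origin. So the growth stops only when the level arc runs into an inner point or into the origin.

Suppose that there is a returning arc. Choose one whose base is minimal for inclusion. Let $z'$ be its inner point, and let $\Delta$ be the disk that it cuts off. By minimality, the other arc from $z'$ does not enter $\Delta$, and the interior of the base contains no inner point. It does contain a critical point $z$, which must be outer. The half-disks around $z$ stay in $\Delta$, so they can only stop at $z'$, and they fill $\Delta$. Thus $z$ is the only critical point inside the base. We conclude that
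\begin{equation}\label{pair}
\parbox{0.82\textwidth}{$z$ and $z'$ are adjacent, both have the label $\sgn(f(z')-f(z))$, and $f(z')$ lies strictly between $f(z)$ and the value at the other neighbour of $z$, if there is one.}
\end{equation}
Push $\Gamma$ across $\Delta$, and slightly beyond the returning arc, so that $f$ is strictly monotone on the new part. This deletes $z$ and $z'$. The other critical points, their values and their labels are unchanged. Repeat the argument with the new curve and region. After fewer than $d/2$ steps there is no returning arc.

If no inner point remains, the half-disks of every outer point stop at the origin. Then the remaining maxima are positive and the remaining minima negative. In this case $f$ is not positive.

If an inner point remains, both of its arcs end on $\{u=0\}$. So $d$ is even and the level is positive. The two arcs cut $\Pi$ into a compact region containing the origin and two unbounded regions. Neither unbounded region has a critical point of $f|_\Gamma$: an inner point would have a returning arc, and the half-disks of an outer point could not stop. So the inner point is the only critical point. It is a positive minimum, with label $-1$. The minimum of $f$ on the compact region is attained only at the origin, so $f$ is positive.

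In both cases, the label of every remaining point is opposite to the sign of its value.

\emph{Step 2: critical values as coordinates.} This is a variant of a theorem of Davis \cite{Da}. For $n\ge1$, let $\mathcal P_n$ be the set of monic polynomials of degree $d$ with exactly $n$ real critical points $z_1<\dots<z_n$, all nondegenerate. Write $P'=d\,Q\prod(y-z_j)$, with $Q$ monic and positive, and put $\lambda_j=P(z_j)$. We claim that
\begin{equation}\label{coord}
P\mapsto\Big(Q,\ \sum z_j,\ \lambda_1,\dots,\lambda_n\Big)
\end{equation}
is a semialgebraic diffeomorphism onto the convex set on which the $\lambda_j$ alternate strictly, with $\lambda_n$ a minimum.

A tangent vector $\dot P$ in the kernel of the differential vanishes at all the $z_j$, and $\dot P'=Q\dot R$ with $\deg\dot R\le n-2$. Rolle's theorem gives $\dot P=0$. Next,
$$(z_n-z_1)^d\le C_d\int_{z_1}^{z_n}|P'|\,dy=C_d\sum|\lambda_{j+1}-\lambda_j|.$$
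So bounded coordinates give bounded polynomials. For such polynomials, $z_j$ and $z_{j+1}$ approach each other if and only if $\lambda_j$ and $\lambda_{j+1}$ do. Thus \eqref{coord} is a proper local diffeomorphism from a connected manifold to a convex one, which proves the claim.

\emph{Step 3: performing the cancellations.} Suppose that $P\in\mathcal P_n$ has labelled critical points and a pair $z,z'$ as in \eqref{pair}. Move every critical value except that of $z$ by a very small amount in the direction of its label. Let the value of $z$ tend to the new value of $z'$, keeping $Q$ and $\sum z_j$ fixed. By Step 2, a subsequence converges to a polynomial $P^*$ in which $z$ and $z'$ have merged into a double root $z^*$ of $(P^*)'$. The other real critical points remain nondegenerate.

Choose a polynomial $U$ of degree less than $n$ which equals the label at each real critical point of $P^*$, and such that $U'(z^*)$ has the sign of $(P^*)'''(z^*)$. For small $t_0$, the path $P^*+tU$, $|t|\le t_0$, is regular and goes from $\mathcal P_n$ to $\mathcal P_{n-2}$. Join $P$ to $P^*-t_0U$ by a straight segment in the coordinates \eqref{coord}. On it every critical value moves strictly in the direction of its label. So this path is regular too, and the two paths match.

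We do this for the successive pairs of Step 1. The small displacements preserve the strict inequalities in \eqref{pair} and the signs of the surviving values. We reach a polynomial $P^\flat$ of the type required in (ii). We then follow $\tau^dP^\flat(y/\tau)$ as $\tau$ decreases from $1$ to $e^{-2}$. This path is regular, and it matches the previous one by the last sentence of Step 1.

\emph{Step 4: estimates.} Put $r=\max_j|B_j(\rho)|^{1/(d-j)}$. Then $r=O(\rho^N)$ for every $N$. Carry out Step 3 for $r^{-d}P_\rho(ry)$, whose coefficients are at most $1$. We get at most $d+1$ smooth semialgebraic paths, whose size and complexity are bounded in terms of $d$. Reparametrize them by Lemma \ref{YG} and undo the scaling. The resulting paths have $C^k$ norm $O(r)$.

Precede them by the original path from $u=2\rho$ to $u=\rho$, slowed down at its end. Fit the whole concatenation into $\rho/2\le u\le2\rho$, with parametrizations which agree at the two ends with those in (i) and (ii). Lemma \ref{splice} makes it regular by an arbitrarily small change. On this interval, all derivatives of order at most $k$ of the coefficients are $O(\rho^N)$ for every $N$. On $(0,\rho/2]$, those of $\tilde P_u$ are $O(r\rho^{-k}(u/\rho)^k)$. Together with the flatness of the $B_j$, this gives (iii).
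\end{proof}

\subsection{Proof of Proposition \ref{proporder}}

Blow up the origin, and then further real points, until the Taylor series of $S$ has normal crossings at every real point of the exceptional divisor $\E$. At a corner of $\E$, $S$ is a monomial times a smooth unit. At any other point, $\E=\{u=0\}$ and $S=u^as$ with $s$ smooth. The Taylor series of $s$ is a unit times the $d$-th power of a formal coordinate transverse to $u$, with $d\ge0$. We call the finitely many points with $d\ge2$ \emph{multiple}. Outside any neighbourhood of them, and near $\E$,
\begin{equation}\label{loj}
|\nabla S(z)|\ge c\,|z|^L.
\end{equation}
Here $z$ is the image in the plane, and $L$ does not depend on the neighbourhood.

Consider a multiple point and any choice of $u$. By the versality of the unfolding of $w^d$ \cite{AGV}, there is a smooth coordinate $w$ such that
\begin{equation}\label{normal}
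S=\pm u^a\Big(w^d+\sum_{j\le d-2}b_j(u)w^j\Big),\qquad b_j(0)=0.
\end{equation}
The Taylor series of the bracket is a Weierstrass polynomial which is a $d$-th power up to a unit, and it has no term in $w^{d-1}$. So it equals $w^d$, and the $b_j$ are flat. On each side $\pm u>0$, the substitution $y=|u|^{a/d}w$ turns $S$ into $\pm P_{|u|}(y)$, with $P$ as in Lemma \ref{horn}. We call the sign in front of $P$ the sign of the side. We call the side \emph{definite} if $P$ is positive.

Each multiple point comes from a real formal branch, and its sides correspond to the two half-branches. Choose a polynomial $G_0$ on the plane, with $G_0(0)=0$, which vanishes identically on none of these branches and satisfies the following rule when $d$ is even:
\begin{equation}\label{rule}
\parbox{0.82\textwidth}{$G_0$ has the sign of the side on every definite side, and the opposite sign on every other side.}
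\end{equation}
This is possible because the local ring of a reduced formal curve has finite codimension in its normalization. Hence leading terms of high order can be prescribed independently on all the branches.

Blow up the multiple points further, until the strict transform of $G_0$ avoids them. This does not change which sides are definite, since the zeros of $s$ are infinitely tangent to $\{w=0\}$. Fix $L$ in \eqref{loj} for this resolution.

We need one more standard fact. If $g$ has finite Milnor number, so does $S'+\epsilon g$, for any germ $S'$ and all but finitely many $\epsilon$. This holds because $\mu\le\mu(g)$ is a Zariski open condition on a finite jet. Let $G$ be a high odd power of $G_0$ plus a generic multiple of $z_1^M+z_2^M$, where $z=(z_1,z_2)$ and $M$ is very large. Then $G$ has finite Milnor number and order at least $L+3$. At each multiple point we can choose $u$ so that $G=\pm u^N$, with $N>a$. The rule \eqref{rule} holds for $G$.

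Use \eqref{normal} with this $u$, and apply Lemma \ref{horn} on every side. This replaces the coefficients $b_j$ by flat functions $\tilde b_j$, for $j<d$, where $b_{d-1}=0$. Cut off the change in a fixed region $\delta/2\le|w|\le\delta$. For small $\rho$, the $w$-derivative stays nonzero there when $u\ne0$. The derivatives of the inverse of the blow-down map grow at most like negative powers of $|u|$. Hence, by (iii) with a large value of $k$, we obtain a smooth function $\tilde S$ on the plane, as $C^k$-close to $S$ as we wish. The difference $\tilde S-S$ is flat at $0$, and $0$ is the only critical point of $\tilde S$.

Now consider $\tilde S+\epsilon G$ for small $\epsilon>0$. Its Milnor number at the origin is finite. By \eqref{loj}, its other critical points tend to the multiple points as $\epsilon\to0$. Near such a point, on the side $u>0$ say, the function is up to sign
$$\tau^dP^\flat(y/\tau)\pm\epsilon u^N,\qquad\tau=e^{-\rho/u}.$$
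Each critical value $\lambda$ of $P^\flat$ gives a curve on which the $y$-derivative vanishes. The function restricts to $\lambda e^{-d\rho/u}\pm\epsilon u^N$ on this curve. If the two terms have the same sign, there is no critical point. By \eqref{rule}, this is what happens on definite sides. If the signs differ, there is exactly one critical point, because $u^{-N-1}e^{-d\rho/u}$ increases from $0$ with positive derivative for small $u$. It is a nondegenerate minimum of $|\lambda|e^{-d\rho/u}-\epsilon u^N$. In this case $P^\flat$ is of type I, so $|P^\flat|$ has a nondegenerate maximum in $y$. The critical point is therefore a nondegenerate saddle.

If $0$ is an extremum of $S$, all sides are definite and no critical point is created. Conversely, suppose that $0$ is an extremum of $\tilde S+\epsilon G$, say a minimum. Near the points of $\E$ which are not multiple, $S$ has the same leading terms as this function. So $S>0$ there off $\E$, every $d$ is even, and every side has positive sign. Along $\{w=0\}$ the term $\epsilon G$ dominates, so $G>0$ on every side. By \eqref{rule} all sides are definite, and $0$ is a minimum of $S$. Thus $\tilde S+\epsilon G$ is allowed in all cases. \qed

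\section{Proof of Theorem \ref{main}: flat points}

Let $D_r$ be the closed disk of radius $r$ centred at the origin. The essential point of the next statement is that $C$ does not depend on $S$.

\begin{prop}\label{propflat}
For every $k\ge1$ there is a constant $C$ with the following property. Let $S$ be smooth on $D_2$, with $0$ as its only critical point, $S(0)=0$ and $\|S\|_{C^{4k}}\le1$. There is a smooth function $\tilde S$, equal to $S$ near $\partial D_2$, with $\|\tilde S\|_{C^k}\le C$ and at most one critical point. Up to an additive constant, its germ at this point is one of the models of Lemma \ref{model}.
\end{prop}

\begin{proof}
Put $K=4k$. All constants below depend only on $k$. After a small change near the unit circle, $f=S|_{\partial D_1}$ is a Morse function. Let $\theta_j$ be its critical points in cyclic order, and let $\sigma_j$ be the sign of the inward derivative of $S$ at $\theta_j$. Put $I_j=[\theta_j,\theta_{j+1}]$ and $h_j=|f(\theta_{j+1})-f(\theta_j)|$.

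\emph{Step 1: spreading the critical points.} Group the arcs $I_j$ into blocks of between $K$ and $2K$ consecutive arcs. If there are fewer than $K$ arcs, use the whole circle as a single block. On a block of length $l$, Rolle's theorem gives
\begin{equation}\label{rolle}
|f^{(p)}|\le Cl^{K-p}\quad(1\le p\le K),\qquad\text{and so}\qquad h_j\le Cl^K.
\end{equation}
Divide each block into equal arcs $I_j^*=[\theta_j^*,\theta_{j+1}^*]$, one for each $I_j$ in it. Then $|I_j^*|\ge l/2K$.

Map $I_j^*$ onto $I_j$ by a rescaled copy of a fixed smooth step function, constant near the ends. Approximate the resulting circle map by a diffeomorphism $H$ with $H(\theta_j^*)=\theta_j$. The isotopy $H_t=(1-t)\,Id+tH$ preserves each block. Its derivatives of order $p$ in $\theta$, and of any order in $t$, are $O(l^{1-p})$ there, for $p\le k$. With \eqref{rolle}, the chain rule gives
\begin{equation}\label{isotopy}
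\|f\circ H_t\|_{C^k}\le C\quad\text{as a function of }(t,\theta).
\end{equation}

\emph{Step 2: gaps.} Let $\Lambda$ consist of $0$ and the critical values of $f$. A \emph{gap} is a bounded component $J$ of $\R\setminus\Lambda$. Build $\Lambda$ by adding the values $f(\theta_j)$ one at a time, and then $0$. Since $x\mapsto x^{1/K}$ is subadditive, adding $f(\theta_{j+1})$ increases $\sum|J|^{1/K}$ by at most $h_j^{1/K}$. By \eqref{rolle}, $\sum h_j^{1/K}\le C$. Hence $\sum_J|J|^{1/K}\le C$, and
$$\sum_{J\subset f(I_j)}|J|^{2/K}\le h_j^{1/K}\sum_J|J|^{1/K}\le C|I_j^*|.$$
So there is a constant $c>0$ for which the following placement is possible. In the interior of $I_j^*$ we put disjoint closed intervals, one of length $c|J|^{2/K}$ for each gap $J\subset f(I_j)$, in the order in which $f$ crosses these gaps.

\emph{Step 3: straightening the level curves.} A component of $S^{-1}(J)\cap D_1$ which meets the circle is a band, fibred by level arcs. It joins two boundary arcs, on which $f$ runs through $J$ in opposite directions. The two intervals placed for these arcs have equal length. So their convex hull is a slab of $D_1$ between two parallel chords. Its width is at least $c'|J|^{4/K}=c'|J|^{1/k}$. Distinct bands are disjoint, so the corresponding pairs of intervals are unlinked, and the slabs are disjoint too.

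Let $T_0$ be a function on $D_1$ which is locally constant off the slabs and, on each slab, is a rescaled step function of the coordinate normal to the chords. We give this step the height $|J|$, and the direction in which $S$ increases across the band. Each slab separates the disk, so $T_0$ is well defined up to a constant. We choose the constant so that $T_0(\theta_j^*)=f(\theta_j)$ for all $j$. By the bound on the widths, $\|T_0\|_{C^k}\le C$.

The bands and the slabs have the same cyclic pattern. So there is an orientation preserving diffeomorphism $\Psi$ of $D_1$, with $\Psi(\theta_j^*)=\theta_j$, which maps each slab onto a closed sub-band of its band and sends the parallel chords to level arcs. To construct it, define it on the circle, then on the slabs, and then on the complementary disks. Let $S^\circ$ be given by Lemma \ref{model}, applied in a small neighbourhood of $0$ disjoint from these sub-bands. For very small $\epsilon>0$, put
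$$T=(1-\epsilon)\,T_0+\epsilon\,S^\circ\circ\Psi.$$
Then $\|T\|_{C^k}\le C$. At every point, $dT_0$ is a nonnegative multiple of $d(S^\circ\circ\Psi)$, and $T_0$ is constant near the critical point of $S^\circ\circ\Psi$. So $T$ has at most one critical point, and it is of model type. Moreover, $f^*=T|_{\partial D_1}$ is a Morse function whose critical points are the $\theta_j^*$. It has the same critical values as $f$, and the inward derivative of $T$ at $\theta_j^*$ has the sign $\sigma_j$.

\emph{Step 4: joining $S$ to $T$.} Consider four paths of functions on the circle:
\begin{itemize}
\item the restrictions of $S$ to circles of radius decreasing from $2$ to $1$;
\item the path $f\circ H_t$;
\item the path $(1-t)\,f\circ H+tf^*$;
\item the restrictions of $T$ to circles of radius decreasing from $1$ to $1/2$.
\end{itemize}
All four are bounded in $C^k$, by \eqref{isotopy} and Step 3. The two middle ones consist of Morse functions with constant critical values.

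Let $\chi$ be a function on the circle equal to $\sigma_j$ near each $\theta_j$, and let $\eta>0$ be very small. Add $\eta t\,\chi\circ H_t$ to the second path and $\eta(1+t)\,\chi\circ H$ to the third. Add to $T$ a small function, supported near the unit circle, with boundary values $2\eta\,\chi\circ H$. Now the middle paths are regular, and each path matches the next. Apply Lemma \ref{splice} with fixed reparametrizations, fitting the four paths into the annulus $1/2\le|z|\le2$. We obtain a function equal to $S$ near the outer circle and to $T$ near the inner one. Extended by $T$ on $D_{1/2}$, it is the required $\tilde S$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. If $S$ is not flat, it is good by Propositions \ref{proporder} and \ref{propfinite}. If $S$ is flat, apply Proposition \ref{propflat} to $S_r/\|S_r\|_{C^{4k}}$, where $S_r(z)=S(rz)$ on $D_2$, and scale back. We get an allowed perturbation, supported in $D_{2r}$, whose $C^k$ distance to $S$ is at most
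$$Cr^{-k}\|S_r\|_{C^{4k}}.$$
This tends to $0$ with $r$. The critical point of the perturbation, if any, has finite Milnor number. So $S$ is good by Proposition \ref{propfinite}. \qed

\section{Proofs of Theorems \ref{maps}, \ref{disk} and \ref{morsif}}

\subsection{Proof of Theorem \ref{maps}}

We may assume that $z_0$ is degenerate. Then $Df(z_0)$ is unipotent, and there are Darboux coordinates centred at $z_0$ in which it is close to the identity. Write $(X,Y)=f(x,y)$. The pair $(X,y)$ is a system of local coordinates with the same orientation as $(x,y)$. Since $f$ preserves area, the form $(X-x)\,dy+(y-Y)\,dX$ is closed. So there is a smooth function $S$ with
\begin{equation}\label{gen}
X-x=S_y(X,y),\qquad Y-y=-S_X(X,y).
\end{equation}
Fixed points of $f$ correspond to critical points of $S$. This correspondence preserves the index and nondegeneracy. A compactly supported $C^{k+1}$-small change of $S$ defines, through \eqref{gen}, an area-preserving map which is $C^k$-close to $f$ and equals $f$ outside a small neighbourhood of $z_0$. The result now follows from Theorem \ref{main}. \qed

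\subsection{Proof of Theorem \ref{disk}}

By the Lefschetz formula, the origin has index $1$. So the function $S$ in \eqref{gen} has an extremum there, and its Hessian vanishes. By Proposition \ref{proporder} or \ref{propflat}, we can approximate $S$ by a function with a single critical point $z_1$, which is an extremum with finite Milnor number and zero Hessian.

Perturb this function as in Section \ref{definite}, choosing the quadratic form so that the new Hessian in the coordinates $(X,y)$ is $\epsilon\,Id$. Here $\epsilon$ is small and has the appropriate sign. The corresponding map of $\D$ has $z_1$ as its only fixed point, with derivative
$$\begin{pmatrix}1&\epsilon\\-\epsilon&1-\epsilon^2\end{pmatrix}.$$
This matrix preserves $x^2+\epsilon xy+y^2$. So it is conjugate to a rotation by a matrix in $SL_2(\R)$ which tends to the identity as $\epsilon\to0$. Its trace is $2-\epsilon^2$, so the rotation is irrational for all but countably many $\epsilon$. Finally, conjugate the map by an area-preserving diffeomorphism close to the identity, supported in the interior of $\D$, which sends $z_1$ to $0$ and has the required derivative there. \qed

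\subsection{Proof of Theorem \ref{morsif}}

By the splitting lemma and finite determinacy, we may assume that $f$ is a polynomial in two variables. This changes the index at most by a sign. Let $\mathbf F_\lambda$ be a real polynomial miniversal deformation of $f$. By openness of versality, for every small $\lambda_0$ this family is a versal deformation of the multigerm of $\mathbf F_{\lambda_0}$ at its critical points. Hence an analytic deformation of one of these real germs is realized by a curve of parameters starting at $\lambda_0$.

Every perturbation in Section \ref{finite} is such a deformation. After finitely many of them, we reach an arbitrarily small $\lambda$ for which $\mathbf F_\lambda$ has exactly $|i|$ real critical points near the origin, all nondegenerate. The set of these $\lambda$ is semialgebraic, and the curve selection lemma gives the deformation $f_t$. \qed

\end{document}
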